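# Sampling polytopes at the speed of interior-point methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample from the uniform distribution, or any exponential tilt of it, on a polytope with $m$ inequalities in $\mathbb R^d$ using $\widetilde O(md^{3/2})$ arithmetic operations. No warm start or rounding is assumed. The algorithm takes $\widetilde O(\sqrt d)$ steps of amortized cost $\widetilde O(md)$, as the Lee–Sidford interior-point method does for dense linear programs. For $m=O(d)$ the best previous sampling bound was $\widetilde O(d^{3.372})$, and ours is $\widetilde O(d^{2.5})$. We also estimate the volume in $\widetilde O(md^2)$ operations, and in subcubic time when $m=O(d)$.

## 1. Introduction

Let $K=\{x\in\mathbb R^d:Ax\ge b\}$ be a polytope with $m$ inequalities, and let $\pi_\theta\propto e^{-\theta\cdot x}\mathbf 1_K$. Interior-point methods optimize over $K$ in $\widetilde O(\sqrt d)$ iterations [LS14], each of amortized cost $\widetilde O(md)$ [LS15]. Since the Dikin walk of Kannan and Narayanan [KN], a long line of work has tried to bring this efficiency to sampling.

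The table lists the best previous bounds, without logarithmic factors. Here $\omega<2.372$ is an achievable exponent for matrix multiplication.

| Method | Iterations | Operations |
|---|---|---|
| Lee–Sidford Dikin walk, warm start (Chen–Kook [CK], Y. Lu [YL]) | $d^2$ | $md^{\omega+1}$ |
| The same walk, cold start (Kook [Ko]) | $d^{41/16}$ | $md^{\omega+25/16}$ |
| Riemannian HMC (Lee–Vempala [LV18]) | $md^{2/3}$ | $m^2d^{\omega-1/3}$ |
| Exact Riemannian HMC (Gatmiry–Kelner–Vempala [GKV]) | $m^{1/3}d^{4/3}$ | not given |
| Rounding by membership queries (Liu–Peng–Stepin–Tang [LPST]) | $d^3$ queries | at most $md$ per query |
| Functional stochastic localization (Gu–Shi–Tian–Yang [GSTY]) | $m$ | $m^2d^{\omega-1}$ |
| **This paper, cold start** | $\sqrt d$ | $md^{3/2}$ |

The volume can be estimated to relative error $\varepsilon$ with $\widetilde O(m^2d^{\omega-1/3}/\varepsilon^2)$ operations [LV18], or with $\widetilde O(d^3/\varepsilon^2)$ membership queries [LPST].

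### Results

As in [GSTY], we work in the real RAM model and are given $x_0,r,R$ with $B(x_0,r)\subseteq K\subseteq B(x_0,R)$. Scalar operations, including $\exp$, $\log$, rounding and drawing a uniform random number, have unit cost. The notation $\widetilde O$ hides powers of the logarithms of $m$, $R/r$, $2+r|\theta|$ and the inverse accuracy.

**Theorem 1.** For every $\theta$ and $\delta\in(0,1/2)$, one can generate a point whose law is within total variation distance $\delta$ of $\pi_\theta$ using $\widetilde O(md^{3/2})$ operations in expectation.

**Theorem 2.** For $\varepsilon\in(0,1)$, one can estimate $\int_Ke^{-\theta\cdot x}dx$, and in particular $\operatorname{vol}K$, within a factor $1\pm\varepsilon$ with probability $3/4$ using $\widetilde O(md^2/\varepsilon^2)$ operations in expectation. If $m=O(d)$, then $\widetilde O(d^{(9+\omega)/4}/\varepsilon^2)$ operations suffice. This exponent is below $2.85$.

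Section 8 shows in addition that the $d^2$ relaxation time of the Lee–Sidford Dikin walk in [CK, YL] is sharp up to logarithms.

Theorem 1 matches the dense linear programming bound of [LS15], but not the later bounds of [CLS, BLSS]. We do not analyze bit complexity or optimize logarithmic factors.

### Method and credit

We anneal through the measures $e^{-\theta\cdot x}\prod_i s_i(x)^{\alpha w_i}$, where $s_i$ are the slacks and $\sum_i w_i\approx d$. There are two main ingredients.

1. **A fast resampler.** A particle that bounces at random off the facets forgets its starting point in time $\widetilde O(\alpha^{-1/2})$. One unit of time can be simulated, without discretization, in $\widetilde O(md)$ operations. We prove contraction in relative entropy. This gives samples that are independent up to a small total variation error, so they can be used to steer the annealing.

2. **A weighted central path of measures.** The weights $w$ follow Lewis weights of the *average* slacks. The Brascamp–Lieb inequality plays the role that an orthogonal projection plays in the Newton step. As a result, Lee–Sidford path following works with a polylogarithmic number of samples in place of each Newton step.

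Barrier annealing is from [LV18, KV], following [CV]. The particle is a factorized bouncy particle sampler [PW, BVD]; reflected kinetic dynamics were used for convex bodies in [LPST]. Testing a kinetic equation against the Brenier map is an idea of J. Lu [JL]. It was applied to piecewise deterministic samplers in [E1, E2], and [E2] also has an additive remainder.

The weight function, mixed norm and potential function are adapted from [LS14], and the fixed-point iteration from [CP]. The matrix maintenance follows [LS15, CLS, BLSS, LV21]. Checking distant constraints rarely is an idea of [MV].

## 2. Preliminaries

Translate and scale so that $x_0=0$ and $r=1$. Put
$$N=2+mR(1+|\theta|)/\delta,\qquad L=C_0\log N,\qquad \zeta=L^{-6}.$$
The constants $C,c$ and those in $\lesssim,\asymp$ are universal and independent of $C_0$, which is chosen last and large. For matrices, $\asymp$ refers to the Loewner order. A quantity is *negligible* if it is at most $N^Ce^{-cL}$. A sum of $(NL)^C$ negligible quantities is negligible, and is at most $N^{-10}$ for large $C_0$.

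**Lifting.** Add a variable $h\le N^2$ and the $d+1$ *cone constraints*
$$h+x_j\ge0\quad(1\le j\le d),\qquad h-\textstyle\sum_jx_j\ge0 .$$
The fibre over each $x\in K$ has length between $(1-\delta)N^2$ and $N^2$. It therefore suffices to treat the lifted polytope with tilt $\theta_*=(\theta,0)$.

From now on $K,d,m$ refer to the lifted polytope. It contains a known unit ball $B(x^\circ,1)$ and has diameter at most $N^3$. The $d$ cone slacks are linear coordinates on $\mathbb R^d$. Every other constraint hyperplane is at distance at least $1$ from the origin.

**Barrier measures.** Let $s_i(x)=a_i\cdot x-b_i$. For $\lambda\in(0,\infty)^m$ with $\sum_i\lambda_i\lesssim d$, and any $\theta$, define
$$\pi=e^{-U}\ \propto\ e^{-\theta\cdot x}\prod_i s_i(x)^{\lambda_i}\,\mathbf 1_K,\qquad \bar s_i=\mathbb E_\pi s_i,\qquad \ell_i=\mathbb E_\pi\log s_i .$$
Write $\|f\|_\psi=\inf\{\sigma:\mathbb E_\pi e^{|f-\mathbb E_\pi f|/\sigma}\le2\}$. This is a seminorm, and the standard deviation satisfies $\operatorname{sd}f\lesssim\|f\|_\psi$. For vectors, write $\|h\|_w^2=\sum_iw_ih_i^2$.

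**Lemma 2.1.**

(a) $\pi(s_i\le u\bar s_i)\lesssim u$ and $\pi(s_i\ge u\bar s_i)\lesssim e^{-cu}$ for all $u>0$. Hence $e^{\ell_i}\asymp\bar s_i$ and $\|\log s_i\|_\psi\lesssim1$.

(b) If $f=\sum_i c_i\log s_i$ and $\sigma^2=\sum_i c_i^2/\lambda_i$, then $\operatorname{Var}f\le\sigma^2$ and $\|f\|_\psi\lesssim\sigma$.

(c) $\|\theta\cdot x\|_\psi\lesssim\sqrt d$.

*Proof.* Part (a) consists of the standard small-ball and tail bounds for a nonnegative log-concave variable; see [La].

For (b), the Brascamp–Lieb inequality [BL] states that $\operatorname{Var}f\le\mathbb E\,\Gamma(f)$ for all smooth $f$, where $\Gamma(f)=\nabla f^\top(\nabla^2U)^{-1}\nabla f$. Here $\nabla^2U=\sum_i\lambda_ia_ia_i^\top/s_i^2$, so Cauchy–Schwarz gives $\Gamma(f)\le\sigma^2$ pointwise for our $f$. Under a Poincaré inequality with constant one, this pointwise bound implies $\|f\|_\psi\lesssim\sigma$ [BGL, §4.4].

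For (c), every log-concave density $e^{-U}$ on $\mathbb R^d$ has $\operatorname{Var}U\le d$ [FMW]. With (b), this gives $\operatorname{sd}(\theta\cdot x)\le\sqrt d+(\sum_i\lambda_i)^{1/2}$. Since $\theta\cdot x$ is a log-concave variable, its $\psi$-seminorm is at most a constant times its standard deviation. ∎

By (a), (b) and duality, for any $f$ the vector $\operatorname{Cov}(\log s,f)$ satisfies
$$\|\operatorname{Cov}(\log s,f)\|_\infty\lesssim\operatorname{sd}f,\qquad \|\operatorname{Cov}(\log s,f)\|_\lambda\le\operatorname{sd}f. \tag{1}$$

Along a path of parameters $(\lambda,\theta)$, define the *score* $f=\sum_i\dot\lambda_i\log s_i-\dot\theta\cdot x$. The derivative of $\mathbb E_\pi\phi$ is $\operatorname{Cov}(\phi,f)$. The *length* of the path is $\int\|f\|_\psi\,dt$.

**Lemma 2.2.** If $\pi,\pi'$ are joined by a path of length $O(\zeta)$, then $\|\ell-\ell'\|_\infty\lesssim\zeta$. Moreover, $1/3\le\pi'/\pi\le3$ outside a set that is negligible for both measures.

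*Proof.* The first claim follows from (1). For an event $E$, Jensen's inequality gives
$$\Big|\frac d{dt}\log\pi_t(E)\Big|=\big|\mathbb E[f-\mathbb Ef\mid E]\big|\le\|f\|_\psi\log\frac2{\pi_t(E)} .$$
So $\log(2/\pi_t(E))$ changes by a factor $e^{O(\zeta)}$ along the path. Hence $\pi(E)\le2\pi'(E)+e^{-L}$. For $E=\{\pi>3\pi'\}$ this gives $3\pi'(E)\le\pi(E)\le3e^{-L}$. Now exchange $\pi$ and $\pi'$. ∎

## 3. The resampler

Let $M\succ0$, use linear coordinates in which $M=I$, and put $n_i=a_i/|a_i|$. We call $M$ *adapted to $\pi$ at level $\alpha$* if, in these coordinates,
$$\text{(A1)}\ \ |a_i|\lesssim\bar s_i,\qquad \text{(A2)}\ \ \sum_i\lambda_i\frac{a_ia_i^\top}{\bar s_i^2}\succeq c\alpha I,\qquad \text{(A3)}\ \ \sum_i\lambda_in_in_i^\top\preceq CI .$$
Condition (A3) implies $\lambda_i\lesssim1$ and $\sum_i\lambda_i\lesssim d$.

**Proposition 3.1.** Let $M=A^\top DA$, with $D\succeq0$ diagonal, be adapted to $\pi$ at level $\alpha\in[\zeta^2/d,1]$. Assume $|\theta|\le N^Ce^L$ in the original coordinates. Suppose we know $D$, $M^{-1}$, $AM^{-1}$ and numbers $\tilde s_i\asymp\bar s_i$.

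Given $X$ with law at most $4\pi$, we can generate $Y$ such that the law of $(X,Y)$ is within negligible total variation distance of $\operatorname{Law}(X)\otimes\pi$. The procedure fails with negligible probability, and its expected cost up to termination or failure is $\widetilde O(md/\sqrt\alpha)$.

In §§3.1–3.3 we use the coordinates in which $M=I$.

### 3.1 The particle

Write $z_-=\max(-z,0)$. Between bounces the particle follows $\dot x=v$, $\dot v=-\theta$. Constraint $i$ causes a *bounce*
$$v\mapsto v-2(n_i\cdot v)n_i\qquad\text{at rate}\qquad\lambda_i\,(a_i\cdot v)_-/s_i(x).$$
The integrated rate is $\lambda_i$ times the total decrease of $\log s_i$ along the path. In particular, the particle cannot reach $\partial K$ after finitely many bounces.

Let $\mu_*=\pi\otimes\mathcal N(0,I)$ and $F(x)=\sum_i\lambda_i\bar s_i/s_i(x)$. By (A1), the total rate at $x$, averaged over a Gaussian velocity, is $O(F(x))$.

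**Lemma 3.2.** We have $\mathbb E_\pi F\lesssim d$, and $\mathbb E_\pi[F\,\mathbf 1\{s_i\le u\bar s_i\}]\lesssim1+du$ for all $i$ and $u>0$.

*Proof.* The density vanishes on $\partial K$ and has an integrable gradient. Let $\bar x$ be its mean. For Lipschitz $\chi$, integrating the divergence of $\chi\,(x-\bar x)\,\pi$ gives
$$\mathbb E[\chi F]=\mathbb E\Big[\chi\Big(d+\sum_j\lambda_j-\theta\cdot(x-\bar x)\Big)+\nabla\chi\cdot(x-\bar x)\Big].$$
Taking $\chi=1$ proves the first claim, and the second for $u\ge1$.

For $u<1$, let $\chi$ equal $1$ for $s_i\le u\bar s_i$, equal $0$ for $s_i\ge2u\bar s_i$, and be affine in between. Its support has probability $O(u)$, and $|\nabla\chi\cdot(x-\bar x)|\le1/u$. By Lemma 2.1(c) and Cauchy–Schwarz, the right side is $O(du+\sqrt{du}+1)$. ∎

**Lemma 3.3.** Started from $\mu_*$, the process has finitely many bounces in finite time and is stationary.

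*Proof.* Kill the process if bounces accumulate. Fix finitely many bounce times and labels in $[0,t]$. The resulting map $(x_0,v_0)\mapsto(x_t,-v_t)$ preserves Lebesgue measure and the energy $\theta\cdot x+|v|^2/2$.

The probability density of this bounce history is the product of the rates at the bounces times $\exp(-\sum_i\lambda_iD_i^-)$, where $D_i^-$ is the total decrease of $\log s_i$. The reversed path has the same rates at its bounces, with $D_i^-$ replaced by the total increase $D_i^+$. Since
$$s_i(x_0)e^{-D_i^-}=s_i(x_t)e^{-D_i^+},$$
a path and its reversal have the same weight under $\mu_*$. Summing over histories shows that the law at time $t$ of the killed process is at most $\mu_*$.

The expected number of bounces by time $t$ is therefore $O(t\,\mathbb E_\pi F)<\infty$. So no killing occurs, and the law at time $t$ equals $\mu_*$. ∎

Set $\gamma=\sqrt\alpha/L^2$. Define a kernel $\mathsf P$ on $K$ as follows: draw $v\sim\mathcal N(0,I)$, run the particle for an independent exponential time of mean $1/\gamma$, and return its position. This kernel preserves $\pi$.

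### 3.2 Entropy contraction

We need one scalar inequality. Put $\Psi(r,z)=\log r+2(1-r)z_-^2$.

**Lemma 3.4.** If $Z\sim\mathcal N(0,1)$ and $0<r\le e^{2L}$, then $\mathbb E\,e^{\Psi(r,Z)/(8L)}\le1$.

*Proof.* With $t=1+(r-1)/(2L)$, the logarithm of the expectation is
$$j(r)=\frac{\log r}{8L}+\log\frac{1+t^{-1/2}}2 .$$
We have $8Lj'(r)=1/r-1/\Theta(r)$, where $\Theta(r)=(t+t^{3/2})/2$. The function $\Theta(r)-r$ is convex, and it vanishes at $r=1$ with negative slope. Thus $j$ increases up to $j(1)=0$, then decreases, and then increases. It remains to check the right endpoint. There $t\ge4$, so $j(e^{2L})\le\frac14+\log\frac34<0$. ∎

Let $\varrho(x)=\max_is_i(x)/\bar s_i$ and
$$\mathcal E(x)=d\,\varrho(x)^2\,\mathbf 1\{\varrho(x)>L\}+\sum_i\lambda_i\log_+\frac{e^{-L}\bar s_i}{s_i(x)} .$$
By Lemma 2.1(a), $\mathbb E_\pi\mathcal E$ is negligible.

**Lemma 3.5.** If $\rho_0/\pi$ is bounded and $\rho=\rho_0\mathsf P$, then
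$$\mathrm{KL}(\rho\|\pi)\le(1-c/L)\,\mathrm{KL}(\rho_0\|\pi)+C\Delta,\qquad\text{where }\Delta=\mathbb E_\rho\mathcal E+\mathbb E_\pi\mathcal E .$$
The constants do not depend on the bound on $\rho_0/\pi$.

*Proof.* Let $(X,V)$ be the state at the exponential time, so that $X\sim\rho$. The law of $(X,V)$ is at most a finite multiple of $\mu_*$. Put
$$H=\mathrm{KL}(\rho\|\pi),\qquad k(X)=\mathrm{KL}\big(\operatorname{Law}(V\mid X)\,\|\,\mathcal N(0,I)\big),\qquad H_v=\mathbb Ek(X).$$
The chain rule and data processing give
$$H+H_v\le\mathrm{KL}(\rho_0\|\pi). \tag{2}$$
It suffices to prove $H\lesssim LH_v+\Delta$.

We use the Brenier–McCann theory [Mc]. There is a convex $\varphi:\mathbb R^d\to\mathbb R$, with gradient in $K$, such that $Y=\nabla\varphi(X)\sim\pi$. Its Alexandrov Hessian $S$ at $X$ satisfies $\rho(X)=\pi(Y)\det S$ almost surely. The functional $\int\rho_t\log\rho_t$ is convex along the laws $\rho_t$ of $(1-t)X+tY$.

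Put $r_i=s_i(Y)/s_i(X)$. The Jacobian equation gives
$$H=\mathbb E\Big[\log\det S+\theta\cdot(X-Y)+\sum_i\lambda_i\log r_i\Big]. \tag{3}$$

*Step 1: the transport cost.* The law of $(X+Y)/2$ has nonnegative relative entropy with respect to $\pi$. Convexity of the entropy therefore gives
$$H\ge\mathbb E\Big[U(X)+U(Y)-2U\big(\tfrac{X+Y}2\big)\Big]\ge\mathbb E\sum_i\lambda_i\Big(\frac{s_i(X)-s_i(Y)}{s_i(X)+s_i(Y)}\Big)^2 .$$
If $\varrho(X),\varrho(Y)\le L$, the last sum is at least $c\alpha|X-Y|^2/L^2$ by (A2). Otherwise (A2) gives
$$\alpha|X-Y|^2\lesssim d\max(\varrho(X),\varrho(Y))^2\le\mathcal E(X)+\mathcal E(Y).$$
Hence $\gamma^2\mathbb E|X-Y|^2\le H+\Delta$. Since $|\mathbb E[V\mid X]|^2\le2k(X)$, we obtain
$$\gamma\,\big|\mathbb E\,(X-Y)\cdot V\big|\le\sqrt{2H_v(H+\Delta)} . \tag{4}$$

*Step 2: momentum balance.* Let $W$ be a smooth vector field, and apply Dynkin's formula to $W(x)\cdot v$ at the exponential time. The initial velocity is centered and independent of the initial position, so
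$$\gamma\,\mathbb E\,W\cdot V=\mathbb E\Big[V^\top(\nabla W)V-\theta\cdot W+\sum_i\lambda_i\frac{a_i\cdot W}{s_i}\,2(n_i\cdot V)_-^2\Big].$$
All terms are integrable because $\mathbb E_\pi s_i^{-1}<\infty$.

Take $W=x-\nabla\varphi_n$, where $\varphi_n$ are mollifications of $\varphi$. The gradients $\nabla\varphi_n$ are uniformly bounded and converge almost everywhere. The Hessians are positive semidefinite and converge almost everywhere to the Alexandrov Hessian. Fatou's lemma for the Hessian term, and dominated convergence for the others, give
$$\gamma\,\mathbb E\,(X-Y)\cdot V\le\mathbb E\Big[V^\top(I-S)V-\theta\cdot(X-Y)+\sum_i2\lambda_i(1-r_i)(n_i\cdot V)_-^2\Big].$$
When we add (3), the tilt cancels:
$$H+\gamma\,\mathbb E\,(X-Y)\cdot V\le\mathbb E\big[V^\top(I-S)V+\log\det S\big]+\mathbb E\sum_i\lambda_i\Psi(r_i,n_i\cdot V). \tag{5}$$

*Step 3: bounding the right side by $H_v$.* Condition on $X$, and use the variational inequality $\mathbb E_Pf\le\mathrm{KL}(P\|Q)+\log\mathbb E_Qe^f$.

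The function $\exp\frac12[v^\top(I-S)v+\log\det S]$ has Gaussian mean one. So the first term on the right of (5) is at most $2H_v$.

Let $k_i(X)$ be the relative entropy of $\operatorname{Law}(n_i\cdot V\mid X)$ with respect to $\mathcal N(0,1)$. We have $\Psi(r,z)\le\Psi(r\wedge e^{2L},z)+\log_+(e^{-2L}r)$, so Lemma 3.4 gives
$$\mathbb E[\Psi(r_i,n_i\cdot V)\mid X]\le8L\,k_i(X)+\log_+(e^{-2L}r_i).$$

The entropy form of the geometric Brascamp–Lieb inequality [CC] states that $\sum_i c_ik_i\le k$ whenever $c_i\ge0$ and $\sum_i c_in_in_i^\top=I$. Adding further directions extends it to $\sum_i c_in_in_i^\top\preceq I$. Thus (A3) gives $\sum_i\lambda_ik_i\lesssim k$. Also $\sum_i\lambda_i\log_+(e^{-2L}r_i)\lesssim\mathcal E(X)+\mathcal E(Y)$.

Substituting these bounds and (4) into (5) yields
$$H\le\sqrt{2H_v(H+\Delta)}+CLH_v+C\Delta .$$
Hence $H\lesssim LH_v+\Delta$, and (2) finishes the proof. ∎

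### 3.3 Simulation

**Lemma 3.6.** From a law at most $5\pi$, one step of $\mathsf P$ can be simulated exactly, outside a negligible failure event, at expected cost $\widetilde O(md/\sqrt\alpha)$.

*Proof.* By domination we may assume stationarity. Condition on the duration $t$.

The failure event is that $|a_i\cdot v|>L\tilde s_i$ for some $i$ at some time. The velocity is affine in time between bounces. So a violation must be visible at time $0$, at time $t$, or just before or after a bounce. By (A1), a Gaussian velocity violates the bound with probability at most $2me^{-cL^2}$, and reflections preserve the Gaussian law. By Cauchy–Schwarz and Lemma 3.2, the expected number of violating bounces is $O(td\sqrt m\,e^{-cL^2})$. Failure is therefore negligible.

Each constraint divides time into its own windows. At the start of a window we compute $s=s_i(x)$ and distinguish two cases.

* If $s>\tilde s_i/d$, the window is *far* and has length $s/(2L\tilde s_i)$. During it $s_i\in[s/2,3s/2]$, so the rate is at most $2\lambda_iL\tilde s_i/s$. We propose bounces at this constant rate and accept each with probability equal to the ratio of the true rate to it. The expected number of proposals is $\lambda_i=O(1)$.

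* Otherwise the window is *near* and has length $1/(2Ld)$. During it $s_i\le2\tilde s_i/d$. At its start, and after every bounce of any constraint, we recompute $s_i$ as a quadratic polynomial in time. We then draw the next bounce time of constraint $i$ exactly, by solving a quadratic equation.

A priority queue orders the events. Each evaluation or bounce costs $O(d)$. Indeed, in the original coordinates a bounce adds a multiple of the stored vector $M^{-1}a_i$ to $v$. The acceleration $-M^{-1}\theta$ and the initial velocity $M^{-1}A^\top D^{1/2}\xi$, with $\xi\sim\mathcal N(0,I_m)$, cost $O(md)$ once.

At every instant, the current window of constraint $i$ has length $\asymp\max(s_i/\bar s_i,1/d)/L$. By Lemma 2.1(a), its expected number of windows is at most
$$1+CLt\,\mathbb E_\pi\min(\bar s_i/s_i,d)=\widetilde O(1+t).$$
By Lemma 3.2, the expected number of bounces during its near windows is $O(t)$, and the expected total number of bounces is $O(td)$. The total cost is $\widetilde O(md(1+t))$, and $\mathbb Et=L^2/\sqrt\alpha$. ∎

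### 3.4 Proof of Proposition 3.1

In the original coordinates, draw $Z$ uniformly from $B(x^\circ,1/2)$ and put $X'=(1-q)X+qZ$, where $q=e^{-3L}$. Obtain $Y$ by applying $CL^2$ steps of $\mathsf P$ to $X'$.

We have $s_i(Z)\ge|a_i|/2$ and $s_i(X')\ge q|a_i|/2$. The bounds on $|\theta|$ and the diameter then give $U(Z),U(X')\le\inf U+e^{2L}$. Also $\inf U\le\log\operatorname{vol}K$. This has two consequences.

First, given $X$, the law of $X'$ has density at most $\exp(e^{3L})$ with respect to $\pi$.

Second, log-concavity gives $\pi(X')\ge\pi(X)\exp(-qe^{2L})$. The map $X\mapsto X'$ has Jacobian $(1-q)^d$, so the unconditional law of $X'$ is at most $5\pi$. By invariance, the same holds after every step of $\mathsf P$.

Apply Lemma 3.5 conditionally on $X$, and average over $X$. The averaged relative entropy starts at most $e^{3L}$. Each step contracts it by $1-c/L$ and adds $O(\mathbb E_\pi\mathcal E)$. It is therefore negligible after $CL^2$ steps. Pinsker's inequality and Lemma 3.6 complete the proof. ∎

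## 4. The weight function

Let $\sigma(u)$ be the vector of leverage scores of $\operatorname{Diag}(e^u)A$. That is, $\sigma(u)$ is the diagonal of the orthogonal projection $\Pi$ onto the column space of this matrix. Put $\kappa=\frac12+\frac1L$ and $\nu=e^{-L}$. For $y\in\mathbb R^m$, define $g=g(y)$ and $\tau=e^g$ by
$$\tau=\sigma(y-\kappa g)+\nu\mathbf 1 . \tag{6}$$
These are regularized Lewis weights with exponent just below one. They satisfy $\nu\le\tau_i\le2$ and $\sum_i\tau_i\le d+1$.

**Lemma 4.1.** The map
$$\mathcal T_y(g)=\frac{2\kappa g+\log(\sigma(y-\kappa g)+\nu\mathbf 1)}{1+2\kappa}$$
is a $\frac23$-contraction in $\|\cdot\|_\infty$, so (6) has a unique solution. The solution $g(y)$ is smooth and $4$-Lipschitz in $\|\cdot\|_\infty$. Along any path,
$$\|\dot g\|_\tau\le\frac{\|\dot y\|_\tau}{1+1/L},\qquad\|\dot g\|_\infty\le\frac{\|\dot y\|_\infty}{1+1/L}+2\|\dot y\|_\tau . \tag{7}$$

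*Proof.* The quantity
$$e^{2\kappa g_i}(\sigma_i+\nu)=e^{2y_i}a_i^\top\Big(\sum_je^{2y_j-2\kappa g_j}a_ja_j^\top\Big)^{-1}a_i+\nu e^{2\kappa g_i}$$
is increasing in $g$. It is multiplied by $e^{2\kappa t}$ when $t\mathbf 1$ is added to $g$. So $\mathcal T_y$ contracts by the factor $2\kappa/(1+2\kappa)\le2/3$. It is $4/(1+2\kappa)$-Lipschitz in $y$, so its fixed point is $4$-Lipschitz.

Differentiating (6) gives $\dot g=J(\dot y-\kappa\dot g)$, where
$$J=2\operatorname{Diag}(\tau)^{-1}\big(\operatorname{Diag}(\sigma)-\Pi\circ\Pi\big)$$
and $\circ$ is the entrywise product. Since $0\preceq\Pi\circ\Pi\preceq\operatorname{Diag}(\sigma)$, the operator $J$ is self-adjoint for $\|\cdot\|_\tau$ with spectrum in $[0,2]$. The implicit function theorem gives smoothness. The formula $\dot g=(I+\kappa J)^{-1}J\dot y$ gives the first bound in (7).

The vector $k=\dot y-\kappa\dot g=(I+\kappa J)^{-1}\dot y$ satisfies $\|k\|_\tau\le\|\dot y\|_\tau$. From $\sum_j\Pi_{ij}^2=\sigma_i$ and $\Pi_{ij}^2\le\sigma_i\sigma_j$, Cauchy–Schwarz gives $|\sum_j\Pi_{ij}^2k_j|\le\sigma_i\|k\|_\tau$. With $\vartheta_i=\sigma_i/\tau_i\in[0,1]$, it follows that
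$$(1+2\kappa\vartheta_i)|\dot g_i|\le2\vartheta_i|\dot y_i|+2\|\dot y\|_\tau .$$
This gives the second bound. ∎

Our exponents will be $\lambda=\alpha w$, with $w=e^z$ and $\alpha\le1$. Define the *weight error* and the matrix
$$\mathbf e=z-g(z-\ell),\qquad G=\sum_iw_i\,a_ia_i^\top/\bar s_i^2 .$$

**Lemma 4.2.** If $\|\mathbf e\|_\infty\le1$, then $w_i\,a_i^\top G^{-1}a_i/\bar s_i^2\lesssim w_i$, and every $M\asymp G$ is adapted at level $\alpha$.

*Proof.* We have $\tau_i\asymp w_i$ and $\tau_i^{1/L}\asymp1$. So the squared row scalings in (6) are $\tau_i^{-2\kappa}w_i^2e^{-2\ell_i}\asymp w_i/\bar s_i^2$. In coordinates where $M=I$, this gives $\sigma_i\asymp w_i|a_i|^2/\bar s_i^2$.

The first claim and (A1) follow from $\sigma_i\le\tau_i$. Condition (A2) follows from $G\asymp I$. Finally,
$$\sum_iw_in_in_i^\top\preceq C\sum_i(\sigma_i+\nu)n_in_i^\top\preceq C(G+m\nu I)\preceq CI,$$
which is (A3). ∎

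## 5. Following the path

### 5.1 The algorithm

Let $\theta_0\cdot x$ be the sum of the cone slacks. The pair $(\alpha,\theta)$ follows a fixed schedule with three phases.

1. With $\alpha=1$ and $\theta=\beta\theta_0$, decrease $\beta$ from $e^L$ to $e^{-L}$. Then move $\theta$ linearly to $e^{-L}\theta_*$ in one step.
2. With $\alpha=1$ and $\theta=\beta\theta_*$, increase $\beta$ from $e^{-L}$ to $1$.
3. With $\theta=\theta_*$, decrease $\alpha$ from $1$ to $\zeta^2/d$.

Within each phase, $\log\beta$ or $\log\alpha$ moves at a constant speed $\asymp L^{-10}/\sqrt d$ per step. There are $T=\widetilde O(\sqrt d)$ steps.

Group the steps into *epochs*. An epoch starting at time $t$ has $\lceil\alpha_t^{-1/2}\rceil$ steps, except that the last is cut off at $T$.

Initially $w_i=1$ for the cone constraints and $w_i=\nu$ for the others. The algorithm has two routines.

**At each epoch boundary,** draw $\lceil L/\zeta^2\rceil+1$ samples from the current measure. Set aside the last one, the *carrier*. Let $\hat\ell$ be the average of $\log s$ over the others. At time $0$ the samples come from Lemma 5.1. Later they come from successive applications of Proposition 3.1, starting from the previous carrier.

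**At each step,** compute $\hat g$ with $\|\hat g-g(z-\hat\ell)\|_\infty\lesssim\zeta$, and put $\mathbf c=\sinh(L^4(z-\hat g))$ entrywise. Replace $z$ by $z+h$, where $h$ minimizes $\langle\mathbf c,h\rangle$ subject to
$$\|h\|_\star:=\max\{\|h\|_\infty,\ L^2\|h\|_w\}\le\zeta .$$
A minimizer has the form $h_i=-\operatorname{sign}(\mathbf c_i)\min(\zeta,u|\mathbf c_i|/w_i)$ for a scalar $u$, which can be found by sorting.

Section 6 explains how to compute $\hat g$ and how to maintain the matrix $M\asymp G$ that the resampler needs.

### 5.2 Analysis

**Lemma 5.1.** The initial measure is within negligible total variation distance of the law under which the cone slacks are independent Gamma variables of shape $2$ and rate $e^L$. Its normalizing constant is known up to negligible relative error. Its weight error is negligible.

*Proof.* The initial density is proportional to this Gamma density times $\prod(s_i/s_i(0))_+^\nu$, where the product is over the non-cone constraints. The product is at most $1$ plus a negligible quantity on $K$. It is negligibly close to $1$ when $|x|\le1/2$, an event that carries all but negligible Gamma mass. This proves the first two claims.

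It also gives $\bar s_i\lesssim e^{-L}$ for cone constraints and $\bar s_i\ge|a_i|/2$ for the others. Evaluate the right side of (6) at $y=z-\ell$ and $g=z$. The scaled cone rows form a square matrix with least singular value at least $N^{-C}e^L$. Each other scaled row has norm $O(\sqrt\nu)$, hence leverage score at most $\nu N^Ce^{-2L}$.

Leverage scores are at most one and sum to $d$, so those of the cone rows are negligibly close to one. Thus $\|\mathcal T_y(z)-z\|_\infty$ is negligible. By contraction, so is $\|\mathbf e\|_\infty$. ∎

For the analysis, interpolate $z$ linearly within each step.

**Lemma 5.2.** Suppose that, up to some step, every $\hat\ell$ is within $\zeta$ of $\ell$ in $\|\cdot\|_\infty$ when it is computed, and every $\hat g$ has the stated accuracy. Then, through the end of that step:

(i) $\|\mathbf e\|_\infty\le L^{-2}$;

(ii) the path within each epoch has length $O(\zeta)$, and $\|\hat\ell-\ell\|_\infty\lesssim\zeta$;

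(iii) $\dot z$ and $\dot\ell$ are $O(\zeta)$ in both $\|\cdot\|_\infty$ and $\|\cdot\|_w$.

*Proof.* We show by induction over the steps that
$$\Phi:=\sum_i\cosh(L^4\mathbf e_i)\le e^L .$$
This implies (i), and it holds initially by Lemma 5.1. Assume it at the start of a step, and freeze the norm $\|\cdot\|_\star$ at that moment. During the step $w$ changes by factors $e^{\pm\zeta}$, so $w_i\lesssim1$ and $\sum_iw_i\lesssim d$.

*The motion of the measure.* The score is $\sum_i\lambda_ih_i\log s_i+f_0$, where $f_0$ comes from the schedule. By Lemma 2.1(b), the first part has $\psi$-seminorm $O(\sqrt\alpha\,\zeta L^{-2})$. By Lemma 2.1(b,c),
$$\|f_0\|_\psi\lesssim\sqrt\alpha\,L^{-10}=\sqrt\alpha\,\zeta L^{-4}.$$
Here we use that $\theta$ changes only when $\alpha=1$. In the step that switches from $\theta_0$ to $\theta_*$, the function $f_0$ is uniformly negligible.

Since $\int\sqrt\alpha\,dt\le2$ over an epoch, (ii) follows from Lemma 2.2. Part (iii) follows from (1).

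*The motion of the target weights.* Put $y=z-\ell$ and $B=\operatorname{Cov}(\log s)\operatorname{Diag}(\lambda)$. Then
$$\dot y=(I-B)h-\operatorname{Cov}(\log s,f_0).$$
By Lemma 2.1(b), $B$ is self-adjoint for $\|\cdot\|_w$ with spectrum in $[0,1]$. Hence $\|(I-B)h\|_w\le\|h\|_w$. This uses the sharp constant in the Brascamp–Lieb inequality.

By (1), $\|Bh\|_\infty\lesssim\zeta L^{-2}$, and $\operatorname{Cov}(\log s,f_0)$ is $O(\zeta L^{-4})$ in both $\|\cdot\|_\infty$ and $\|\cdot\|_w$. Therefore $\|\dot y\|_\star\le(1+CL^{-2})\zeta$.

Since $g$ is $4$-Lipschitz, $\mathbf e$ moves by $O(\zeta)$ during the step. So $\tau_i/w_i=1+O(L^{-2})$ throughout, and (7) gives
$$\|\dot g\|_\star\le\Big(\frac1{1+1/L}+\frac C{L^2}\Big)\zeta\le\Big(1-\frac1{2L}\Big)\zeta . \tag{8}$$

*The potential.* Let $Q$ be the norm of $\mathbf c$ dual to $\|\cdot\|_\star$. Then $\langle\mathbf c,h\rangle=-\zeta Q$, so (8) gives
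$$\langle\mathbf c,\dot{\mathbf e}\rangle\le-\zeta Q/(2L),\qquad\|\dot{\mathbf e}\|_\star\le2\zeta .$$
Throughout the step $\|\mathbf e-(z-\hat g)\|_\infty\lesssim\zeta$. Hence $|\sinh(L^4\mathbf e_i)-\mathbf c_i|\lesssim L^{-2}(1+|\mathbf c_i|)$. The norm $\|\cdot\|_\star$ is invariant under sign changes of coordinates, so
$$\frac{\dot\Phi}{L^4\zeta}\le-\frac Q{2L}+\frac C{L^2}(m+Q)\le m-\frac Q{4L}.$$
If $\Phi\ge e^L$, then $Q\gtrsim\|\mathbf c\|_\infty/L^2\gtrsim e^L/(mL^2)$, and therefore $\dot\Phi<0$. So $\Phi$ never exceeds $e^L$. ∎

## 6. Linear algebra

### 6.1 Computing $\hat g$

Suppose $M\asymp G$ and $M^{-1}$ is available. Start from $z$ and apply $\mathcal T_{z-\hat\ell}$ approximately, $\lceil L\rceil$ times.

In each iteration, estimate $\sigma_i$ by the average of $(\Pi\xi)_i^2$ over $\lceil L/\zeta^2\rceil$ fresh standard Gaussian vectors $\xi$. Outside a negligible event, all relative errors are at most $\zeta$. Round each coordinate of the new iterate to a grid of mesh $\zeta$ with a fresh uniform shift. By contraction, all iterates stay within $O(1)$ of $z$, and the final error is $O(\zeta)$.

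Applying $\Pi$ requires solving a linear system whose matrix is $\asymp G$, as in Lemma 4.2. Richardson iteration preconditioned by $M$ computes $\Pi\xi$ with error at most $e^{-4L}|\xi|$ in $O(Lmd)$ operations. The resulting error in $\log(\sigma_i+\nu)$ is negligible. Because the grid is randomly shifted, the rounded iterates *equal* those obtained with exact solves, outside a negligible event.

Thus $\hat g$ costs $\widetilde O(md)$ per step.

### 6.2 Maintaining $M$

Define the *ideal run* to be the algorithm with exact independent samples and exact linear solves. Its sequence $(z,\hat\ell)$ does not depend on $M$. By Lemma 2.1(a), Bernstein's inequality and §6.1, it satisfies the hypotheses of Lemma 5.2 outside a negligible event. In this subsection, condition on such a sequence.

Write $\mathbf u_i(t)=(z_i,\ell_i)$ and $\hat{\mathbf u}_i(t)=(z_i,\hat\ell_i)$. For $t>0$, the estimate is the one available before any sampling at time $t$. These two pairs differ by $O(\zeta)$.

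For each row we store $(\tilde w_i,\tilde s_i)$. *Refreshing* the row sets this pair to $(w_i,e^{\hat\ell_i})$. All rows are refreshed at time $0$. At time $t>0$, row $i$ is refreshed if
$$|\hat{\mathbf u}_i(t)-\hat{\mathbf u}_i(t-2^k)|>1/L\quad\text{for some power }2^k\text{ dividing }t .$$
The time since the last refresh splits into $O(L)$ dyadic intervals, none of which triggered a refresh. Hence $\tilde w_i\asymp w_i$ and $\tilde s_i\asymp\bar s_i$ at all times.

Draw independent uniform variables $\upsilon_1,\dots,\upsilon_m\in[0,1]$ once, at the start. Set
$$p_i=\min(1,L\tilde w_i),\qquad M=\sum_{i:\ \upsilon_i\le p_i}\frac{\tilde w_i}{p_i\tilde s_i^2}\,a_ia_i^\top .$$
We have $\mathbb EM\asymp G$. By Lemma 4.2, each random summand is at most $(C/L)G$. The matrix Chernoff bound [Tr] gives $M\asymp G$ with probability at least $1-2de^{-cL}$ at each time. The variables $\upsilon_i$ may be reused because the ideal sequence is independent of them.

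**Lemma 6.1.** Maintaining $M^{-1}$ and $AM^{-1}$ over all $T$ steps costs $\widetilde O(md^{3/2})$ in expectation.

*Proof.* Multiplication and inversion of $k\times k$ matrices cost $O(k^{5/2})$ [CW]. If $k\le d$ summands of $M$ change, the Woodbury formula, applied in $k\times k$ blocks, updates both matrices in $O(md\sqrt k)$ operations. If $k>d$, and at time $0$, we compute them from scratch in $O(md^{3/2})$ operations.

Let $2^j$ be the largest power of two dividing $t$, and suppose row $i$ is refreshed at time $t$. Then the increments of $\mathbf u_i$ over the last $2^j$ steps have total length at least $1/(2L)$. Take the shortest final segment of steps with this property. Each increment is $O(\zeta)$, so $w_i\asymp w_i(t)$ on that segment. By Cauchy–Schwarz,
$$w_i(t)\lesssim L^2\,2^j\sum_{t-2^j\le t'<t}w_i(t')\,|\mathbf u_i(t'+1)-\mathbf u_i(t')|^2 .$$
Sum over $i$ and use Lemma 5.2(iii). The refreshed rows have total weight $O(L^24^j)$.

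A refreshed row changes $M$ only if it is included before or after the refresh, which has probability $O(Lw_i(t))$. So the expected number of changed summands is $\widetilde O(4^j)$. By Jensen's inequality, the expected cost at time $t$ is $\widetilde O(2^jmd)$. There are at most $T/2^j$ such times for each $j$, so the total is $\widetilde O(Tmd)$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

*Removing the barrier.* Let $\pi_T$ be the final measure, at $\alpha=\zeta^2/d$. Consider decreasing $\alpha$ to $0$ with $w$ fixed. By Lemma 2.1(b), this path has length
$$\lesssim\int_0^{\zeta^2/d}\sqrt{d/\alpha}\;d\alpha=2\zeta .$$
So Lemma 2.2 applies to $\pi_T$ and the target $\pi_{\theta_*}$. Their density ratio is proportional to $\phi=\prod_is_i^{-\lambda_i}$.

Draw $X_0,\dots,X_{\lceil L\rceil}$ from $\pi_T$. For $j\ge1$, accept $X_j$ with probability $\min\{1,\phi(X_j)/(9\phi(X_0))\}$, and output the first accepted point. Outside a negligible event, all these ratios lie in $[1/81,1]$. In the ideal run, the output is therefore within negligible distance of the target.

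*Comparing the real and ideal runs.* Couple the two runs until their first discrepancy. The probability of a discrepancy is at most the sum, over all subroutine calls, of the error of the real call on the input it would receive in the ideal run.

In the ideal run, outside a negligible event, Lemma 5.2 holds and $M\asymp G$. Hence $M$ is adapted, by Lemma 4.2. The initial samples and the linear solves have negligible error, by Lemma 5.1 and §6.1.

A carrier is not used between its creation and the next epoch boundary. Conditionally on all other information at that boundary, it therefore still has the law from which it was drawn. By Lemmas 5.2(ii) and 2.2, after conditioning away a negligible event, that law is at most four times the current measure. So Proposition 3.1 applies to the first call at the boundary. It also applies to each subsequent call, whose ideal input is an exact sample. The total discrepancy probability is negligible.

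*Cost.* Sampling at the start of an epoch costs $\widetilde O(md/\sqrt\alpha)$. For every epoch but the last, this is $\widetilde O(md)$ per step of the epoch. The last epoch and the final sampling cost $\widetilde O(md^{3/2})$. Together with Section 6, the expected cost up to termination, failure or discrepancy is at most some $W=\widetilde O(md^{3/2})$.

Abort after $W/\delta$ operations, or if an operation is undefined. By Markov's inequality this adds $O(\delta)$ to the error. Failures and discrepancies have probability at most $\delta$, so the expected cost is at most $2W$. Finally, drop the lifted coordinate and rescale $\delta$ by a constant. ∎

### Proof of Theorem 2

Run the algorithm with $\delta=c\varepsilon$. Let $\pi^0,\dots,\pi^{n-1}$ be the measures at the epoch boundaries, and let $\pi^n=\pi_{\theta_*}$. Then $n=\widetilde O(\sqrt d)$. Let $Z_j$ be their normalizing constants. Lemma 5.1 gives $Z_0$.

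At boundary $j$, draw $n'=\lceil Cn/\varepsilon^2\rceil$ additional samples, which are not used for steering. Estimate $Z_{j+1}/Z_j$ by the average of the ratio of the unnormalized densities.

In the ideal run these estimates are independent, given the path. By Lemma 2.2, setting the ratio to zero where $\pi^{j+1}>3\pi^j$ changes them with negligible probability and introduces negligible relative bias. After this truncation, each sample has relative variance at most $4$. The product of the estimates therefore has relative variance at most $(1+4/n')^n-1\le\varepsilon^2/100$. Chebyshev's inequality gives the required accuracy.

The comparison with the real run is unchanged. The cost is $\widetilde O(n'md^{3/2})=\widetilde O(md^2/\varepsilon^2)$.

*The case $m=O(d)$.* We can now also maintain the Gram matrix $AM^{-1}A^\top$ within the bound of Lemma 6.1. Keep $k=\lceil\sqrt d\,\rceil$ carriers and simulate their particles together. In each application of $\mathsf P$, particles that finish early wait for the others, which costs a logarithmic factor. Each particle runs for total expected time $\widetilde O(\sqrt d/\varepsilon^2)$.

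Put $u=k^{(\omega-3)/2}$. Replace the windows of Lemma 3.6 by common blocks of length $u/(2L)$. At the start of a block, one matrix product gives every $a_i\cdot x$ and $a_i\cdot v$ for all $k$ particles, at cost $O(d^2k^{\omega-2})$.

For a given particle, call constraint $i$ near if $s_i\le u\tilde s_i$ at that moment, and far otherwise. A far slack changes by a factor of at most $2$ in the block. Draw its proposals for the block in advance; their expected number is $O(u\bar s_i/s_i)$.

After a bounce, the polynomial describing $s_i$ can be updated in $O(1)$ operations from the Gram matrix. We do this only for near constraints and for far constraints with a pending proposal. Future proposals are independent of the past trajectory, given the state at the start of the block. So a bounce at $x$ has expected cost
$$\widetilde O\Big(1+\sum_i\min\{1,u\bar s_i/s_i(x)\}\Big).$$
Summing Lemma 3.2 over dyadic ranges of $s_i/\bar s_i$ bounds this by $\widetilde O(m(1+du))=\widetilde O(d^2u)$ per particle per unit time.

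At the end of the block, another matrix product recovers all positions and velocities from the recorded bounces. Velocity draws and evaluations of density ratios are batched in the same way. The cost per unit time for all particles is
$$\widetilde O\big(d^2k^{\omega-2}/u+kd^2u\big)=\widetilde O\big(d^{2+(\omega-1)/4}\big).$$
Multiplying by $\sqrt d/\varepsilon^2$ proves the claim. ∎

## 8. The quadratic bound for the Dikin walk is sharp

For $p\ge4$, the Lee–Sidford metric of [YL] is
$$g_0(x)=\sum_iw_i^{1-2/p}\beta_i\beta_i^\top,\qquad\beta_i=a_i/s_i(x).$$
Here $w_i$ are the $\ell_p$ Lewis weights. They are the leverage scores of this sum, and they satisfy $w_i=\|\beta_i\|^p\le1$, where $\|\cdot\|$ is the norm defined by $g_0(x)^{-1}$.

**Proposition 3.** For every $d\ge2$ and $p\ge4$, there is a polytope described by $3d-1$ inequalities on which the Metropolis walk with uniform target and proposal $\mathcal N(x,\eta^2g_0(x)^{-1}/d)$ has spectral gap $O(\eta^2p^2/d^2)$.

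*Proof.* Take $[-1,1]\times[0,1]^{d-1}$ with coordinates $x_0,\dots,x_{d-1}$. Add the redundant constraints $x_j+(1+x_0)/(100p)\ge0$ for $j\ge1$.

One of the two constraints on $x_0$ alone has slack at most $1$, so $\|e_0\|\le1$. Let $J$ be the set of $j\ge1$ with $x_j\in[1/4,1/2]$, and fix $j\in J$.

Only three rows involve $x_j$, so their leverage scores sum to at least one. They are $\beta=e_j/x_j$, the row $-e_j/(1-x_j)$, whose norm is at most $\|\beta\|$, and the redundant row $\beta'$. Thus $\max(\|\beta\|,\|\beta'\|)\ge3^{-1/p}$. A direct calculation gives $\|\beta-\beta'\|\le0.12/p$. Both norms are therefore at least $1-2/p$, and both weights are at least $1/16$. For every vector $h$,
$$h^\top g_0h\gtrsim\sum_{j\in J}\Big[h_j^2+\Big(h_j+\frac{h_0}{100p}\Big)^2\Big]\gtrsim\frac{|J|\,h_0^2}{p^2}.$$
Hence $(g_0^{-1})_{00}\lesssim p^2/(1+|J|)$.

Under the uniform law $|J|$ is binomial with parameters $d-1$ and $1/4$, so $\mathbb E(g_0^{-1})_{00}\lesssim p^2/d$. The function $x_0$ thus has variance $1/3$ and Dirichlet form $O(\eta^2p^2/d^2)$. ∎

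In [YL], $p=O(\log m)$ and $\eta\le1$, so the relaxation time on this example is $\Omega(d^2/\log^2d)$.
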